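\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\E}{\mathrm e}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{{\bf Steady spiral density waves in collisionless stellar discs}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the flat gravitational Vlasov--Poisson system has compactly supported solutions in which a differentially rotating disc of stars carries a rigidly rotating spiral pattern. The number of arms $m\ge2$ is arbitrary, and their shape on a given annulus can be prescribed up to an arbitrarily small error. The amplitude and the pattern speed are small. The distribution function is built on KAM tori, whose weights serve as bifurcation parameters.
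\end{abstract}

\section{Introduction}

B.~Lindblad's idea that the arms of a galaxy are a wave became a quantitative theory in 1964, with the work of Lin and Shu \cite{LS}. Their hypothesis is that a self-gravitating disc can carry a spiral pattern which keeps its shape and rotates rigidly, while the stars rotate differentially and pass through it. The basic model of a disc of stars is the flat Vlasov--Poisson system. Does this system have an exact solution of that kind?

There are classical reasons for doubt. By the anti-spiral theorem of Lynden-Bell and Ostriker \cite{LO}, extended to stellar discs by Shu \cite{Sh}, a neutral mode which is neither degenerate nor resonant is not a spiral. Toomre \cite{To} showed that Lin--Shu wave packets drift radially, and the spirals seen in simulations are transient (see \cite{SM}). Approximately self-consistent stellar spirals were computed by Contopoulos and Grosb{\o}l \cite{CG}, and nonlinear spirals in fluid discs were studied asymptotically and numerically in \cite{ST,LG}. The exact solutions known to us are of other types. They include axisymmetric states \cite{Re,Sc,SW}, Freeman's elliptical bars \cite{Fr}, whose potential is quadratic, and systems of separate nearly spherical bodies \cite{CDD,JS}.

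We answer the question affirmatively in Theorem \ref{main}. In particular, we obtain trailing spirals close to logarithmic ones, with any number $m\ge2$ of arms, any pitch angle and any finite number of turns. There is no external field and no softening of gravity. The waves are slow, like the kinematic waves of Lindblad and Kalnajs \cite{Ka} and the linear modes of nearly Keplerian discs in \cite{Tr,JT}. The velocity distribution of the disc is adapted to the pattern, and we make no claim about stability.

The first difficulty is that a spiral neutral mode requires a double eigenvalue. We show that products of averages over Kepler ellipses form a complete system, so that the linear response of the disc can be prescribed almost at will. The weights of the orbits then supply the bifurcation parameters. Adjusting a free function of the background state in order to control several eigenvalues is a technique used by Kozlov and Lokharu \cite{KL} for water waves; the transversality condition we need is Arnold's (see \cite{CV}). The second difficulty is that a spiral potential has in general no second integral, so the usual ansatz for the distribution function is unavailable. We use KAM tori instead. Each torus depends on the potential with a loss of derivatives. We prove that after integration over all tori the loss is less than the one derivative gained by the gravitational potential.

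Section 2 introduces the background disc and the dispersion equation. In Sect.~3 we solve an inverse problem for this equation. The main theorem is stated at the beginning of Sect.~4. The tori and their density are studied in Sects.~4.1 and 4.2, and the proof is completed in Sects.~4.3--4.5.

\section{Statement of the Problem}

A razor-thin disc is described by a distribution function $f\ge0$ of time, position $x\in\RR^2$ and velocity $v\in\RR^2$, subject to
\begin{gather}
\partial_tf+v\cdot\nabla_xf+\nabla U\cdot\nabla_vf=0,\label{V}\\
U=\cG\Sigma:=\int\frac{\Sigma(x')\,dx'}{|x-x'|},\qquad \Sigma=\int f\,dv.\label{P}
\end{gather}
Here $\cG=2\pi(-\Delta)^{-1/2}$. Let $r,\theta$ be polar coordinates, $p$ the radial velocity and $L$ the angular momentum, so that $dx\,dv=dr\,d\theta\,dp\,dL$. In a frame rotating with angular speed $\Omega$ the Hamiltonian of a star is
\[
H=\frac{p^2}2+\frac{L^2}{2r^2}-\Omega L-U=\frac{|v-\Omega x^\perp|^2}{2}-V,\qquad V=U+\frac{\Omega^2r^2}2 .
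\]
A {\it steady wave with pattern speed} $\Omega$ is a compactly supported Lipschitz function $f(x,v)\ge0$ such that $\Sigma\in C^\infty$ and $f$ is invariant under the flow of $H$ with $U=\cG\Sigma$. Rotating it through the angle $\Omega t$ gives a solution of \eqref{V}, \eqref{P}.

Two facts hold for any smooth $U$. First, if $G$ vanishes near $-\infty$, then $G'(-H)/2\pi$ is invariant and has density $G(V)$. Second, since $\dot L=\partial_\theta U$, the density of any compactly supported invariant function satisfies
\begin{equation}\label{torque}
\int\Sigma\,\partial_\theta U\,dx=0.
\end{equation}

We fix an integer $m\ge2$; all potentials, densities and tori are $2\pi/m$-periodic in $\theta$. We write $\|\cdot\|_s$ for the norm of $H^s(\RR^2)$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing.

\subsection{Axisymmetric discs}

The Kuzmin disc \cite{BT} has potential $U_K=(r^2+b^2)^{-1/2}$ and density $\Sigma_K=bU_K^3/2\pi$. We take $b>0$ small and truncate the disc far away. Let $\zeta$ be a smooth non-increasing function, equal to $1$ on $[0,1]$, positive on $[0,2)$ and zero on $[2,\infty)$. Put
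\[
R=b^{-1/2},\qquad\Sigma_0=\zeta(r/R)\Sigma_K,\qquad U_0=\cG\Sigma_0 .
\]
By scaling, $U_K-U_0=bR^{-2}P_b(x/R)$, where the radial functions $P_b$ are bounded uniformly in $b$ with all derivatives. Hence $U_0'=(1+O(b))U_K'$ for $r\le3R$, and
\begin{equation}\label{U0}
U_0=\mathrm{const}+\frac1r-\frac{b^2}{2r^3}+O(b^3)\quad\text{in }C^\infty_{loc}(0,\infty),
\end{equation}
with a constant of order $b^2$. Let $W=\Sigma_0'/U_0'$ for $r\le 2R$ and $W=0$ beyond. Since $2\pi\Sigma_K'/U_K'=3b/(r^2+b^2)\le3/(2r)$, and the derivative of the cut-off contributes $O(bR^{-2})$, we have for small $b$
\begin{equation}\label{W}
0\le2\pi W\le\frac8{5r},\qquad W\to0\ \text{ in }C^\infty_{loc}(0,\infty)\text{ as }b\to0 .
\end{equation}
The density $\Sigma_0$ is produced by the function $F_0$ of the energy defined by $F_0(-U_0)=W/2\pi$. Locally uniformly in $E<0$,
\begin{equation}\label{F0}
F_0(E)=\frac{3b}{4\pi^2}E^2\,(1+O(b)).
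\end{equation}

\subsection{Nearly Keplerian orbits}

The Kepler ellipse with eccentricity $e$ and $L=c^{-1/2}$ is given by
\begin{equation}\label{kep}
\frac1r=c+\rho\cos w,\quad p=\sqrt c\,e\sin w,\quad\rho=ce,\quad E(e,c)=\frac{c(e^2-1)}2,
\end{equation}
where $dw/d\theta=1$ and $E$ is the energy. In the potential $U_0$ the function $u=1/r$ satisfies $u_{\theta\theta}+u=L^{-2}(1-\frac32b^2u^2+O(b^3))$, by \eqref{U0}. First-order averaging gives for its frequency the value $1+\frac32b^2L^{-4}+O(b^3)$, and this expansion can be differentiated in $E$ and $L$.

Fix a rectangle $Q=[e_0,e_1]\times[c_0,c_1]\subset(0,1)\times(0,\infty)$. For small $b$ and $(e,c)\in Q$ there is therefore an orbit $(r,p)=Z^0(w;e,c)$ in the potential $U_0$ with energy $E(e,c)$, with pericentre at $w=0$, and with
\[
\frac{dw}{d\theta}=\alpha(c):=1+\frac32b^2c^2 .
\]
As $b\to0$, $Z^0$ tends to \eqref{kep} in $C^\infty$ with respect to $(w,e,c)$. We shall use the values of $c$ in the closed set
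\[
D=\{c\in[c_0,c_1]:\ |n+l\alpha(c)|\ge b^3l^{-2}\ \text{ for all }n,l\in\mathbb Z,\ l\ne0\}.
\]

\begin{lemma}\label{dio}
The measure of $[c_0,c_1]\setminus D$ tends to zero with $b$, and
\begin{equation}\label{log}
b^2\int_D\frac{|l|\,dc}{|n+l\alpha(c)|}\le C\log(2+|l|),\qquad l\neq0,
\end{equation}
where $C$ does not depend on $b,n,l$.
\end{lemma}
\begin{proof}
If $n=-l$, then $|n+l\alpha|=\frac32b^2c^2|l|$. If $n\ne-l$ and $3c_1^2b^2|l|\le1$, then $|n+l\alpha|\ge1/2$. In both cases no $c$ is excluded and \eqref{log} holds. Let $3c_1^2b^2|l|>1$. Only $O(b^2|l|)$ values of $n$ exclude anything, each an interval of length $O(b|l|^{-3})$, and summation proves the first claim. The left side of \eqref{log} is at most $C\int|\alpha+n/l|^{-1}d\alpha$, taken over a set of measure less than one on which $|\alpha+n/l|\ge b^3|l|^{-3}\ge C^{-1}|l|^{-5}$.
\end{proof}

\subsection{Linear approximation}

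Let $\cE$ be the completion of the real functions in $C_0^\infty(\RR^2)$ with zero angular mean in the norm $\|\ph\|_\cE^2=\langle\cG^{-1}\ph,\ph\rangle$. It embeds in $H^{1/2}_{loc}$. On such functions $-\Delta\ge4/r^2$, because $m\ge2$. The square root is operator monotone, so
\begin{equation}\label{hardy}
2\pi\|\ph\|^2_\cE\ge2\int r^{-1}\ph^2\,dx .
\end{equation}

A {\it weight} is a real smooth function $a(c,\rho)$ with compact support in $\{0<\rho<c\}$; it may change sign. For a function $\psi(r)$ we put $\psi^\sharp(u)=u^{-2}\psi(1/u)$, and we let
\[
T_n\chi(c,\rho)=\frac1{2\pi}\int_0^{2\pi}\chi(c+\rho\cos w)\cos nw\,dw .
\]
For $\ph=\sum\ph_n(r)\E^{in\theta}$ and $\psi=\sum\psi_n(r)\E^{in\theta}$ in $\cE$ define
\begin{equation}\label{Sa}
\langle S_a\ph,\psi\rangle=\sum_{n\ne0}\iint a\;T_n\ph_n^\sharp\;\overline{T_n\psi_n^\sharp}\;2\pi\rho\,d\rho\,dc .
\end{equation}
Lemma \ref{limit} will show that $S_a$ is the limit, as $b\to0$, of the density response of a population of stars of size $O(b^2)$. The response is of order one because the orbits precess at a rate of order $b^2$. The limiting {\it dispersion equation} is
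\begin{equation}\label{disp}
\ph=\cG S_a\ph,\qquad\ph\in\cE .
\end{equation}

The form \eqref{Sa} is bounded by $L^2$ norms over an annulus, so $\cG S_a$ is compact and self-adjoint in $\cE$. It commutes with rotations and reflections. It is thus determined by its restrictions to the spaces $\cE_n=\{\psi(r)\cos n\theta\in\cE\}$, $n=m,2m,\dots$. If $\ph_n^\sharp$ and $\overline{\psi_n^\sharp}$ are replaced by $\E^{i\xi u}$ and $\E^{i\xi'u}$, the integral in \eqref{Sa} is $O((1+|\xi+\xi'|)^{-j})$ for all $j$. Hence on each $\cE_n$ the operator $S_a$ is bounded in every $H^s$, and solutions of \eqref{disp} are smooth.

\section{Inverse problem for the dispersion equation}

\begin{theorem}\label{inv}
Let $r_1>1$, $\sigma\in C^\infty([1,r_1];\mathbb C)$, $k\in\mathbb N$ and $\delta>0$. There are weights $a_0,a_1,a_2,a_3$ with the following properties.
\begin{itemize}
\item[\rm(i)] For $a=a_0$ the solutions of \eqref{disp} in $\cE_m$ form a two-dimensional space $\cN$. It has a basis $\psi_j\cos m\theta=\cG(\sigma_j\cos m\theta)$, $j=1,2$, such that $\|\sigma_1+i\sigma_2-\sigma\|_{C^k[1,r_1]}<\delta$.
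\item[\rm(ii)] For $a=a_0$ there are no nonzero solutions in $\cE_n$, $n>m$.
\item[\rm(iii)] The forms of $S_{a_1},S_{a_2},S_{a_3}$ span the symmetric bilinear forms on $\cN$.
\end{itemize}
\end{theorem}

The main step is the following completeness property. Put
\[
q_a(\chi,\tilde\chi)=\iint a\;T_m\chi\;T_m\tilde\chi\;2\pi\rho\,d\rho\,dc .
\]

\begin{lemma}\label{compl}
Let $B\in C_0^\infty((0,\infty)^2)$ be real and symmetric. There are weights $a^j$, supported in a fixed compact subset of $\{0\le\rho<c\}$, such that $q_{a^j}$ tends to
\[
q(\chi,\tilde\chi)=\iint B(u,u')\chi^{(m)}(u)\tilde\chi^{(m)}(u')\,du\,du'
\]
in the norm of bilinear forms on $H^s(\RR)\times H^{1/2-s}(\RR)$, for every $s$.
\end{lemma}
\begin{proof}
Let $\hat q(\xi,\xi')=q(\E^{i\xi u},\E^{i\xi'u})$, and similarly for $q_a$. We use the variables $\kappa=\xi+\xi'$ and $z=\xi\xi'$. Regard $a$ as a function of $(c,y)\in\RR\times\RR^2$ with $\rho=|y|$, and write its Fourier transform as
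\begin{equation}\label{ahat}
\int a\,\E^{i(c\kappa+y\cdot\eta)}\,dc\,dy=A\Big(\kappa,\frac{\kappa^2-\eta\cdot\eta}4\Big).
\end{equation}
With $\omega_w=(\cos w,\sin w)$, the product $T_m\E^{i\xi u}\,T_m\E^{i\xi'u}$ is the mean over $w,w'$ of $\exp i\big(c\kappa+y\cdot(\xi\omega_w+\xi'\omega_{w'})+m(w-w')\big)$. Since $|\xi\omega_w+\xi'\omega_{w'}|^2=\kappa^2-4z\sin^2\frac{w-w'}2$, we get
\[
\hat q_a=MA:=\frac1{2\pi}\int_0^{2\pi}A\Big(\kappa,z\sin^2\frac\vartheta2\Big)\cos m\vartheta\,d\vartheta .
\]
Here $Mz^n=0$ for $n<m$, and
\begin{equation}\label{mom}
Mz^n=\frac{(-1)^m(2n)!}{4^n(n-m)!\,(n+m)!}\,z^n,\qquad n\ge m .
\end{equation}
We have to solve $MA=\hat q=(-z)^m\hat B$, where $\hat B=\iint B\,\E^{i(\xi u+\xi'u')}du\,du'$.

Let $B$ be supported in the square $[c_*-\rho_*,c_*+\rho_*]^2$ with $\rho_*<c_*$. Let $\mathcal K$ consist of the Fourier transforms of all real symmetric smooth kernels supported there. They are entire functions of $(\kappa,z)$. Multiplication by $z$ preserves $\mathcal K$. The operator $\partial_z$ is a bijection of $\mathcal K$: in the variables $(u+u')/2$ and $t=u-u'$, in which the kernels are even in $t$, its inverse acts on kernels as $-2t^{-1}\partial_t$. Take $X\in\mathcal K$ with $\partial_z^mX=\hat B$ and put
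\begin{gather*}
Y=(2z\partial_z+1)(z\partial_z+1)\cdots(z\partial_z+m)X\in\mathcal K,\\
A(\kappa,z)=\int_0^1Y(\kappa,4t(1-t)z)\,dt .
\end{gather*}
Since $\int_0^1(4t(1-t))^ndt=4^nn!^2/(2n+1)!$, formula \eqref{mom} gives $MA=(-z)^m\partial_z^mX=\hat q$.

For this $A$ the right side of \eqref{ahat} is an average of values of $Y$ at points where
\[
\xi+\xi'=\kappa,\qquad(\xi-\xi')^2=(1-\tau)\kappa^2+\tau\,\eta\cdot\eta,\qquad0\le\tau\le1 .
\]
If $\kappa,\eta$ are real, so are $\xi,\xi'$, and the average is $O((1+|\kappa|)^{-N})$ for all $N$, uniformly in $\eta$. For complex $\kappa,\eta$ we use the inequality $|\im\sqrt{\mathbf w\cdot\mathbf w}|\le|\im\mathbf w|$, $\mathbf w\in\mathbb C^3$, which gives
\[
|\im\xi|+|\im\xi'|=\max(|\im\kappa|,|\im(\xi-\xi')|)\le\max(|\im\kappa|,|\im\eta|).
\]
By the Paley--Wiener--Schwartz theorem, \eqref{ahat} defines a real distribution $a$, radial in $y$ and supported in $|c-c_*|+|y|\le\rho_*$.

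Mollify $a$ on the scale $1/j$. Then cut it off in so small a neighbourhood of $y=0$ that its Fourier transform changes by at most $j^{-1}(1+|\kappa|)^{-j}$. This gives weights $a^j$ such that $\hat q_{a^j}-\hat q\to0$ locally uniformly and $|\hat q_{a^j}-\hat q|\le C_N(1+|\kappa|)^{-N}$. Consequently
\[
(1+|\xi|)^{-s}(1+|\xi'|)^{s-1/2}\,|\hat q_{a^j}-\hat q|\le o(1)\,(1+|\xi+\xi'|)^{-2},
\]
and Schur's test completes the proof.
\end{proof}

\begin{lemma}\label{stab}
Let $K_0,\dots,K_3$ be compact self-adjoint operators in a real Hilbert space. Suppose that $\cN=\ker(I-K_0)$ is two-dimensional and that the forms of $K_1,K_2,K_3$ span the symmetric forms on $\cN$. If self-adjoint $K_j'$ are close to $K_j$, then there is $\lambda\in\RR^3$ such that $I-K_0'-\sum_{j=1}^3\lambda_jK_j'$ has a two-dimensional kernel. Both $\lambda$ and this kernel depend smoothly on the $K_j'$, and $\lambda=0$ when $K_j'=K_j$. If only $K_0$ is changed, by $tK$, and the form of $K$ vanishes on $\cN$, then $\lambda=O(t^2)$.
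\end{lemma}
\begin{proof}
The Schur complement on $\cN$ is a symmetric $2\times2$ matrix. To first order it equals the restriction of the perturbation to $\cN$, so its derivative in $\lambda$ is invertible. The implicit function theorem gives $\lambda$ for which it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inv}]
Integrating $m$ times and cutting off, we extend $\re\sigma$ and $\im\sigma$ to linearly independent functions $\sigma_1,\sigma_2$ such that $u^{-1}\sigma_j(1/u)=\beta_j^{(m)}(u)$ with $\beta_j\in C_0^\infty(0,\infty)$. Then
\[
\int\sigma_j\psi\,r\,dr=(-1)^m\int\beta_j\,(\psi^\sharp)^{(m)}du .
\]
Let $\psi_j\cos m\theta=\cG(\sigma_j\cos m\theta)$. Every self-adjoint operator in $\cE_m$ whose range lies in the span of these two functions has a form of the type treated in Lemma \ref{compl}. Let $K_0$ be the orthogonal projector onto the span, and let $K_1,K_2,K_3$ be a basis of such operators.

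Write $\chi_j=\psi_j^\sharp$. We claim that
\begin{equation}\label{indep}
(\chi_1^{(m)})^2,\quad\chi_1^{(m)}\chi_2^{(m)},\quad(\chi_2^{(m)})^2\quad\text{are linearly independent.}
\end{equation}
Indeed, for large $u$ the $\chi_j$ are analytic, and they tend to zero as $u\to\infty$. A quadratic form in two variables factors over $\mathbb C$. So if \eqref{indep} failed, a nontrivial real combination of the $\chi_j^{(m)}$, and hence of the $\chi_j$, would vanish for large $u$. The corresponding Newtonian potential in $\RR^3$ would have zero Cauchy data on a disc around the origin. It would vanish identically, contrary to the independence of $\sigma_1,\sigma_2$.

Let $\mathfrak A$ be the set of weights for which (i) and \eqref{indep} hold. Approximate $K_0,\dots,K_3$ by Lemma \ref{compl} and apply Lemma \ref{stab}. We obtain weights with two-dimensional solution spaces, whose bases tend to $\psi_j\cos m\theta$ in $\cE$. The operators $S_a$ converge as maps from $H^s_{loc}$ to $H^{s-1/2}$, while $\cG$ gains one derivative. So the bases and their densities converge in $C^\infty_{loc}$, and $\mathfrak A$ is not empty.

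Choose $a_0\in\mathfrak A$ for which the (finite) dimension of the space of solutions in $\bigoplus_{n>m}\cE_n$ is least, and let $\chi_j$ now refer to $a_0$. We have
\[
T_n\chi=\frac{\rho^n}{2^nn!}\chi^{(n)}(c)+O(\rho^{n+2}),
\]
so the three products $T_m\chi_i\,T_m\chi_j$ are linearly independent by \eqref{indep}. This gives weights satisfying (iii).

Suppose that $\psi\cos n\theta\ne0$ is a solution with $n>m$. Then $T_n\psi^\sharp\not\equiv0$ by \eqref{disp}. Comparing the coefficients of $\rho^{2m}$, we see that $(T_n\psi^\sharp)^2$ is not a combination of the three products. Hence there is a weight $a'$ whose form vanishes on $\cN$ but not at $\psi\cos n\theta$. Lemma \ref{stab} gives a curve $a_0+ta'+O(t^2)$ in $\mathfrak A$. Along it, the Schur complement on the solution space in $\bigoplus_{n>m}\cE_n$ equals $-t$ times the form of $S_{a'}$, up to $O(t^2)$. It is nonzero for small $t\ne0$, so the dimension drops. This contradiction proves (ii).
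\end{proof}

\section{Existence of spiral density waves}

\begin{theorem}\label{main}
Let $m\ge2$, $r_1>1$, $\sigma\in C^\infty([1,r_1];\mathbb C)$, $k\in\mathbb N$ and $\delta>0$. For every sufficiently small $b$ there are $\varepsilon_0,C>0$ with the following property. Whenever $0<\varepsilon<\varepsilon_0$ and $|\Omega|<\varepsilon_0$, the system \eqref{V}, \eqref{P} has an $m$-fold symmetric steady wave $f$ with pattern speed $\Omega$ such that $\|\Sigma-\Sigma_0\|_{C^k(\RR^2)}\le C\varepsilon$ and
\begin{equation}\label{shape}
\Big\|\frac{\Sigma-\Sigma_0}\varepsilon-\re\big(\sigma(r)\E^{im\theta}\big)\Big\|_{C^k(1\le r\le r_1)}<\delta .
\end{equation}
The mean angular velocity of the stars satisfies
\begin{equation}\label{rot}
\Big|\frac1\Sigma\int\frac L{r^2}f\,dv-\frac{32\sqrt2}{35\pi}\,r^{-3/2}\Big|<\delta\qquad\text{for }1\le r\le r_1 .
\end{equation}
\end{theorem}

For example, let $\sigma=\exp(im\cot\iota\,\log r)$ with $0<\iota<\pi/2$, let $k=2$, and let $\delta$ be small. On each circle in the annulus $\Sigma$ then has exactly $m$ local maxima. They lie on curves which are $C^1$-close to the logarithmic spirals $\theta=-\cot\iota\,\log r+2\pi j/m$ of pitch angle $\iota$. In particular, $\Sigma$ has no mirror symmetry. By \eqref{rot}, for small $\Omega$ the stars overtake the pattern at a rate depending on $r$, and the arms are trailing.

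In Sects.~4.1 and 4.2 the rectangle $Q$ is arbitrary and $b$ is small.

\subsection{Invariant tori}

A map $P$ between graded Fr\'echet spaces is tame if locally $\|P(X)\|_s\le C_s(1+\|X\|_{s+d})$ for all $s$, with a fixed $d$. It is smooth tame if all its derivatives are tame. Products, compositions, integrations and the inversion of diffeomorphisms are smooth tame \cite[Part II]{Ha}. We use the following form of the Nash--Moser theorem \cite[Theorem III.3.3.1]{Ha}.

\medskip
{\it Let $\mathcal A(P,X)$ be a smooth tame map of tame spaces, defined near $(P_0,X_0)$ and vanishing there. Suppose that
\[
D_X\mathcal A(P,X)\,\mathcal V(P,X)Y=Y+\mathcal Q(P,X)\{\mathcal A(P,X),Y\},
\]
where $\mathcal V$ and $\mathcal Q$ are smooth tame families of linear and bilinear maps. Then near $P_0$ the equation $\mathcal A=0$ has a smooth tame solution $X(P)$ with $X(P_0)=X_0$.}
\medskip

On the part of the level $H=E$ where $\dot\theta>0$ we have $L=\Lambda$, with
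\[
\Lambda=\Omega r^2+r\sqrt{2(E+V)-p^2},\qquad h:=\frac1{\dot\theta}=\frac{\partial\Lambda}{\partial E}=\frac{\partial\Lambda}{\partial U}=\frac r{\sqrt{2(E+V)-p^2}} .
\]
Taking $\theta$ as time, we get $d(r,p)/d\theta=J\nabla\Lambda$. Here $\nabla=(\partial_r,\partial_p)$ and $J$ is the rotation through $\pi/2$. A torus $(r,p)=Z(\theta,w;e,c)$ is invariant if
\begin{equation}\label{tor}
\cF:=\partial Z-J\nabla\Lambda(\theta,Z;E(e,c))=0,\qquad\partial=\partial_\theta+\alpha(c)\partial_w .
\end{equation}
Let $\mathcal X$ be the tame space of smooth functions of $(\theta,w,e)$ with values in the Banach algebra $\mathrm{Lip}(D)$, and let $[\,\cdot\,]$ denote the mean over $(\theta,w)$. By the definition of $D$, the operator $\partial^{-1}$ is tame on elements of $\mathcal X$ with zero mean.

\begin{proposition}
For $U-U_0$ small in $H^\infty(\RR^2)$ and small $\Omega$, equation \eqref{tor} has a solution $Z\in\mathcal X^2$. It is a smooth tame function of $(U,\Omega)$ and equals $Z^0$ at $(U_0,0)$.
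\end{proposition}
\begin{proof}
We use the moving frame of \cite{LGJV}. Put $X\wedge Y=JX\cdot Y$ and $N=JZ_w/|Z_w|^2$, so that $Z_w\wedge N=1$. Let $\cL=\partial-J\nabla^2\Lambda$ be the linearization of $\cF$, and let $\Theta=\cL N\wedge N$. We have $\cL Z_w=\cF_w$. Also $\partial(X\wedge Y)=\cL X\wedge Y+X\wedge\cL Y$, since $J\nabla^2\Lambda$ is traceless. It follows that
\begin{equation}\label{frame}
\cL(\tau Z_w+\nu N)=(\partial\tau+\Theta\nu)Z_w+(\partial\nu)N+\tau\cF_w-\nu(\cF_w\wedge N)N .
\end{equation}
Write the derivative of $Z^0$ in $c$ at fixed $E$ as $\tau Z_w+\nu N$. Then \eqref{tor} and \eqref{frame} give $\partial\nu=0$ and $\nu[\Theta]=-\alpha'(c)$. Thus $[\Theta]\ne0$ at $Z^0$, and hence nearby.

Let $N^0$ be the value of $N$ at $Z^0$. Put $\mathcal A=\cF+\eta N^0$, with an additional unknown $\eta(e,c)$. For every $Z$ we have $[Z_w\wedge\cF]=[Z_w\wedge Z_\theta]-[Z_w\cdot\nabla\Lambda]=0$, whence
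\[
\eta=[Z_w\wedge\mathcal A]/[Z_w\wedge N^0].
\]
So $\cF$ is linear in $\mathcal A$, and $\mathcal A=0$ implies \eqref{tor}. Given $Y$, choose $\eta'$ so that $Y'=Y-\eta'N^0$ satisfies $[Z_w\wedge Y']=0$. Solve
\[
\partial\nu=Z_w\wedge Y',\qquad\partial\tau+\Theta\nu=Y'\wedge N,\qquad[\tau]=0,
\]
where $[\nu]$ is fixed by the solvability of the second equation. By \eqref{frame}, the map $\mathcal VY=(\tau Z_w+\nu N,\eta')$ satisfies the hypothesis of the theorem quoted above.
\end{proof}

We restrict $(U,\Omega)$ to a neighbourhood of $(U_0,0)$, depending on $b$, in which $\|U-U_0\|_{C^{101}}+|\Omega|\le b$ and the norm of $Z-Z^0$ in $C^{100}$ with values in $\mathrm{Lip}(D)$ is at most $b$. We extend $Z-Z^0$ to $[c_0,c_1]$, linearly in the gaps of $D$ and by constants at the ends. Comparison with \eqref{kep} then gives two properties, with bounds independent of $b$.
\begin{itemize}
\item The map $(\theta,w,e,c)\mapsto(\theta,r,p,L)$ is bi-Lipschitz.
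\item For each $c$ the map $(\theta,w,e)\mapsto(\theta,r,r')$, where $r'=-\Lambda_p$, is an embedding. In particular, $\pi_c:(\theta,w,e)\mapsto x$ is a submersion.
\end{itemize}

\subsection{The density carried by the tori}

Let $g(E,c)$ be smooth and, as a function of $(e,c)$, supported in a fixed compact subset of the interior of $Q$. Define
\[
f_g[U,\Omega](x,v)=\int_Dg(H,c)\,\mathbf 1_c(x,v)\,dc .
\]
Here $\mathbf 1_c=1$ if $\dot\theta>0$ and $(r,p)$ lies inside the curve $Z(\theta,\cdot\,;e,c)$ with $E(e,c)=H$; otherwise $\mathbf 1_c=0$. The function $f_g$ is invariant and compactly supported. It is Lipschitz, since by the first property above a segment of length $t$ meets the tori only for $c$ in an interval of length $O(t)$.

The density $\Sigma_g$ of $f_g$ satisfies
\begin{equation}\label{dens}
\langle\Sigma_g,\psi\rangle=\int_Ddc\int g\,dE\int d\theta\iint_{\rm inside}\psi h\,dr\,dp .
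\end{equation}
The curves are traversed clockwise, so by Green's formula the inner integral equals
\[
\int_0^{2\pi}\psi\,r\arcsin\frac p{\sqrt{2(E+V)}}\;r_w\,dw .
\]
We pass to the coordinates $(\theta,r,r')$ and integrate out $r'$ and $c$. This shows that $\Sigma_g\in C_0^\infty$ and that $\Sigma_g$ is a smooth tame function of $(U,\Omega)$. At $(U_0,0)$ we have $\|\Sigma_g\|_{C^s}\le C_s\|g\|_{C^s}$ uniformly in $b$. The density $\Sigma_g[U_0,\Omega]$ is radial: in this case $L$ is conserved and each torus has a dense orbit, so it lies in a level set of $L$.

We now vary $U$ in the direction $\ph$. Let $\hat\ph_{nl}(e,c)$ be the coefficient of $\E^{i(n\theta+lw)}$ in the restriction of $h\ph$ to the torus. The variation $\tau Z_w+\nu N$ of $Z$ is mapped by $\cL$ to $J\nabla(h\ph)$. By \eqref{frame},
\[
\partial\nu=\partial_w(h\ph),\qquad\partial\tau+\Theta\nu=-N\cdot\nabla(h\ph).
\]
In particular,
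\begin{equation}\label{nu}
[\Theta][\nu]=-[N\cdot\nabla(h\ph)]-[h\ph\,\partial^{-1}\Theta_w].
\end{equation}
The area swept outwards by the curve is $\nu\,dw$. Hence \eqref{dens} gives for the derivative $D\Sigma_g$ with respect to $U$
\begin{multline}\label{der}
\langle D\Sigma_g\ph,\psi\rangle=\int\mu_g\ph\psi\,dx\\
+4\pi^2\int_D\!\int g\,\Big(\sum_{l\ne0}\sum_n\frac{l\,\hat\ph_{nl}\overline{\hat\psi_{nl}}}{n+l\alpha}+[\nu]\,\hat\psi_{00}\Big)dE\,dc .
\end{multline}
The coefficient $\mu_g$ comes from the variation of $h$. It is supported in a fixed annulus, and $|\mu_g|\le C\sup|g|$.

\begin{lemma}\label{key}
We have $|\langle D\Sigma_g\ph,\psi\rangle|\le C_g\|\ph\|_{2/5}\|\psi\|_{2/5}$, uniformly for $(U,\Omega)$ near $(U_0,0)$. If the term with $[\nu]$ is omitted, one can take $C_g=Cb^{-2}\sup|g|$ with $C$ independent of $b$.
\end{lemma}
\begin{proof}
We use the averaging lemma of DiPerna and Lions \cite{DL}: if $Y(\theta,r,r')$ has bounded support and $(\partial_\theta+r'\partial_r)Y=Y_0+\partial_{r'}Y_1$, then the $H^{1/4}$ norm of $\int Y\,dr'$ is bounded by a constant times the sum of the $L^2$ norms of $Y,Y_0,Y_1$.

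For $c\in D$ the field $\partial$ has the form $\partial_\theta+r'\partial_r+\beta\partial_{r'}$ in the coordinates $(\theta,r,r')$, with $\beta$ bounded in $C^1$. Let $q(\theta,w,e)$ vanish for $e$ near $e_0$ and $e_1$. Apply the averaging lemma to the product of $q$, a test function $y$ and the Jacobian of the change of variables. We obtain
\[
\Big|\int y\,q\,\ph\circ\pi_c\,d\theta\,dw\,de\Big|\le C\|q\|_{C^1}\big(\|y\|_{L^2}+\|\partial y\|_{L^2}\big)\|\ph\|_{-1/4}.
\]
By duality, the Fourier coefficients of $q\,\ph\circ\pi_c$ satisfy
\begin{equation}\label{aver}
\sum_{n,l}\int\frac{|(q\,\ph\circ\pi_c)_{nl}|^2}{1+|n+l\alpha|^2}\,de\le C\|q\|^2_{C^1}\|\ph\|_{-1/4}^2,\qquad c\in D .
\end{equation}

{\it The sum in \eqref{der}.} Let $\varkappa(e)$ be a cut-off equal to $1$ on the support of $g$. Put $A_{nl}(c)=\|\varkappa\hat\ph_{nl}\|_{L^2(de)}$ and
\[
I(\ph)=b^2\sum_{l\ne0}\sum_n\int_D\frac{|l|\,A_{nl}^2}{|n+l\alpha|}\,dc .
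\]
By the Cauchy--Schwarz inequality it suffices to prove $I(\ph)\le C\|\ph\|^2_{2/5}$. Since $I^{1/2}$ is a seminorm and $31/80<2/5$, this follows by dyadic decomposition from
\begin{equation}\label{dyad}
I(\ph)\le CM^{31/40}
\end{equation}
for $\|\ph\|_0=1$ and Fourier support in $M\le1+|\xi|\le2M$. For such $\ph$, since $\pi_c$ is a submersion,
\begin{equation}\label{triv}
\begin{gathered}
\sum(1+|n|+|l|)^{2j}A_{nl}^2\le CM^{2j}\quad(0\le j\le70),\\
\sum\|\varkappa\,\partial_c\hat\ph_{nl}\|^2_{L^2(de)}\le CM^2\quad\text{for a.e. }c .
\end{gathered}
\end{equation}
Put $M'=M^{41/40}$. We split $I$ into three parts.

The terms with $|n|+|l|>M'$ contribute at most $CM^{140}(M')^{-137}\le C$, by \eqref{log} and \eqref{triv} with $j=70$.

The part where $|n|+|l|\le M'$ and $|n+l\alpha|\ge1$ is at most
\[
CM'\sup_{c\in D}\Big(\sum A_{nl}^2\Big)^{1/2}\Big(\sum\frac{A_{nl}^2}{1+|n+l\alpha|^2}\Big)^{1/2}\le CM'M^{-1/4}=CM^{31/40}.
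\]

For the remaining part, divide $[c_0,c_1]$ into $O(M^{5/4})$ intervals $\Delta$ of length at most $M^{-5/4}$. In each interval meeting $D$ pick $c_\Delta\in D\cap\Delta$. If $|l|\le M'$ and $|n+l\alpha|<1$ somewhere in $\Delta$, then $|n+l\alpha(c_\Delta)|<2$. Summing over these pairs and using \eqref{aver} and \eqref{triv}, we get
\begin{align*}
\sum\sup_\Delta A_{nl}^2&\le2\sum A_{nl}(c_\Delta)^2+2|\Delta|\int_\Delta\sum\|\varkappa\,\partial_c\hat\ph_{nl}\|_{L^2(de)}^2\,dc\\
&\le CM^{-1/2}.
\end{align*}
By \eqref{log}, each interval contributes at most $CM^{-1/2}\log(2M)$ to $I$. The total is $CM^{3/4}\log(2M)$, and \eqref{dyad} is proved.

{\it The term with $[\nu]$.} We have $\ph_r\circ\pi_c=(r_e^2+r_w^2)^{-1}(r_e\partial_e+r_w\partial_w)(\ph\circ\pi_c)$. After an integration by parts, \eqref{nu} becomes
\[
\varkappa[\nu]=[q_1\,\ph\circ\pi_c]+\partial_e[q_2\,\ph\circ\pi_c],
\]
where $q_1,q_2$ are bounded in $C^2$ for fixed $b$. By \eqref{aver}, a map $\ph\mapsto[q\,\ph\circ\pi_c]$ is bounded from $H^{-1/4}$ to $L^2(de)$. It is therefore bounded from $H^{3/4}$ to $H^1$, and by interpolation from $H^{1/4}$ to $H^{1/2}$. Pairing $H^{-1/2}$ with $H^{1/2}$ in $e$, we bound the term by $C_g\|\ph\|_{1/4}\|\psi\|_{1/4}$.
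\end{proof}

\subsection{Functional-analytic setup}

Take $a_0,\dots,a_3$ from Theorem \ref{inv}, applied with an error so small that the $C^k$ norm of $\re((\sigma_1+i\sigma_2-\sigma)\E^{im\theta})$ on $1\le r\le r_1$ is less than $\delta/2$. Below, $a$ ranges over a bounded subset of their span. We put
\[
g_a=\frac{3b^2c^2}{4\pi}\,a(c,ce).
\]
To make the disc rotate we reverse most of the retrograde orbits, as in \cite{LB}. For small $\gamma>0$ let
\[
g_*=(1-\gamma)F_0(E)\,\zeta_*(E)\,\beta_*(c).
\]
Here $\zeta_*\in C_0^\infty(-3,0)$, $0\le\zeta_*\le1$, $\zeta_*=1$ on $[-2,-\gamma]$, and $\beta_*\in C_0^\infty(\gamma^{-2},\gamma^{-2}+1)$ is nonnegative with integral one. We choose $\gamma$ first, then $Q$ containing all the supports in its interior, and then $b$. The function
\[
f^\circ(x,v)=f_{g_a+g_*}[U,\Omega](x,v)-f_{g_*}[U,-\Omega](x,-v)
\]
is invariant, because $v\mapsto-v$ reverses both time and $\Omega$. Its density $\Sigma^\circ[U,a,\Omega]$ equals $\Sigma_{g_a}[U,0]$ when $\Omega=0$.

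For small $\Omega$ and $r\le3R$, the function $U_0+\Omega^2r^2/2$ is a smooth function of $r^2$ with negative derivative. We may thus define $G_{a,\Omega}$ by
\[
G_{a,\Omega}(U_0+\Omega^2r^2/2)=\Sigma_0-\Sigma^\circ[U_0,a,\Omega],\qquad r\le3R .
\]
We extend it by zero to the left. We extend it slightly to the right by continuing $U_0$ and $\Sigma_0$ smoothly to small negative $r^2$. Let $G$ belong to a finite-dimensional subspace of $C_0^\infty(U_0(2R),U_0(0))$, to be chosen in Lemma \ref{onto}. Our ansatz is
\begin{equation}\label{ans}
f=\frac1{2\pi}(G_{a,\Omega}+G)'(-H)+f^\circ\quad\text{for }r<3R,
\end{equation}
and $f=0$ for $r\ge3R$. When $(U,\Omega)$ is near $(U_0,0)$, it vanishes near $r=3R$. So $f$ is invariant, Lipschitz and compactly supported. Its density is
\[
\Sigma[U,a,G,\Omega]=(G_{a,\Omega}+G)(V)+\Sigma^\circ[U,a,\Omega],
\]
and $\Sigma[U_0,a,0,\Omega]=\Sigma_0$. Here and below, functions of $V$ or $U_0$ are set equal to zero for $r\ge3R$.

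\begin{lemma}\label{pos}
Let $\gamma$ be small, then $b$ small, and then $(U,G,\Omega)$ close to $(U_0,0,0)$. Then $f\ge0$ and \eqref{rot} holds.
\end{lemma}
\begin{proof}
Take a compact interval in $(-\infty,0)$ whose interior contains all values of $E$ and of $-1/r$ on the ellipses \eqref{kep} with $(e,c)\in Q$. If $H$ lies in it, the first term of \eqref{ans} equals $F_0(H)+O(b^2)+o(1)$, where $o(1)$ refers to $(G,\Omega)\to0$. Also $f^\circ\ge-(1-\gamma)F_0(H)-Cb^2$, so $f>0$ by \eqref{F0}. For other values of $H$ we have $f^\circ=0$, and $G_{a,\Omega}'$ takes the values $\Sigma_0'/(U_0'+\Omega^2r)\ge0$. These are bounded away from zero on the support of $G$. Hence $f\ge0$.

At $(U_0,0,0)$ and for $1\le r\le r_1$, as $b\to0$,
\[
\frac fb\to\frac3{4\pi^2}\min(E,0)^2\Big(1+(1-\gamma)\,\mathrm{sgn}L\;\zeta_*(E)\int_{L^{-2}}^\infty\beta_*\,dc\Big),
\]
where $E=|v|^2/2-1/r$. As $\gamma\to0$, the bracket tends to $2$ for $L>0$ and to $0$ for $L<0$. The mean azimuthal velocity of the limit is
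\[
\frac2\pi\sqrt{\frac2r}\;\frac{\int_0^1t^2(1-t^2)^2dt}{\int_0^1t(1-t^2)^2dt}=\frac{32\sqrt2}{35\pi}\,r^{-1/2}.
\]
Now \eqref{rot} follows by continuity.
\end{proof}

Put $\cS(\ph)=\Sigma[U_0+\ph,a,0,\Omega]-\Sigma_0$, so that $\cS(0)=0$. For fixed $b$, tameness and Lemma \ref{key} give a number $d\ge 2$ such that, for smooth $\ph$ in a small ball of $H^d$ and all $s'\ge0$,
\begin{equation}\label{two}
\begin{gathered}
\|D\cS(\ph)\psi\|_{s'}\le C_{s'}\big(\|\psi\|_{s'+d}+\|\ph\|_{s'+d}\|\psi\|_d\big),\\
\|D\cS(\ph)\psi\|_{-2/5}\le C\|\psi\|_{2/5},
\end{gathered}
\end{equation}
uniformly in $a$ and small $\Omega$. We take $d$ so large that the second derivatives of $\cS$ in $(\ph,\Omega)$ are also bounded from $H^d\times\RR$ to $L^2$. By the second estimate, $\cS$ extends continuously to the whole ball in $H^d$. The next lemma is a nonlinear interpolation argument of a familiar kind (cf.~\cite{Ta}).

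\begin{lemma}\label{interp}
On this ball $\|\cS(\ph)\|_{s-9/10}\le C_s\|\ph\|_s$ for all $s\ge d$. Moreover, $D\cS(0)$ is bounded from $H^s$ to $H^{s-9/10}$ for all $s\ge2/5$.
\end{lemma}
\begin{proof}
Let $\ph^j$ be the Fourier truncation of $\ph$ to $|\xi|\le2^j$, with $\ph^{-1}=0$, and let $u_j=\cS(\ph^j)-\cS(\ph^{j-1})$. By \eqref{two}, for $s'>s$,
\[
\|u_j\|_{-2/5}\le C2^{j(2/5-s)}\|\ph\|_s,\qquad\|u_j\|_{s'}\le C2^{j(s'+d-s)}\|\ph\|_s .
\]
Write $s-\frac9{10}=-\frac25(1-t)+s't$. Interpolation gives
\[
\|u_j\|_{s-9/10}\le C\,2^{j(\frac45(1-t)+td-\frac9{10})}\|\ph\|_s .
\]
For large $s'$ the number $t$ is small and the exponent is negative, so we can sum over $j$. The second claim follows from \eqref{two} by linear interpolation with large $s'$.
\end{proof}

\subsection{The neutral spiral mode}

At $\Omega=0$ we have $D\cS(0)=W+S_a^b$, where
\[
S^b_a\ph=D\Sigma_{g_a}\ph-\frac{\partial_r\Sigma_{g_a}}{U_0'}\,\ph ,
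\]
everything being evaluated at $(U_0,0)$. By \eqref{der} this operator commutes with rotations. On $\cE$ the term with $[\nu]$ vanishes, and $S_a^b$ is symmetric there. It also commutes with reflections on $\cE$, since $r$ is even in $w$ along $Z^0$.

\begin{lemma}\label{limit}
As $b\to0$, $\cG S_a^b\to\cG S_a$ in the operator norm of $\cE$. On $\cE_m$ the operators $S^b_a$ are bounded in $H^s$, $s\ge0$, uniformly in $b$.
\end{lemma}
\begin{proof}
The multiplication terms are $O(b^2)$ in $C^\infty$. For smooth $\ph,\psi$ the coefficients in \eqref{der} decay rapidly, uniformly in $b$. Each term with $n+l\ne0$ tends to zero, and by \eqref{log} so does their sum. For $l=-n$ we have
\[
\frac l{n+l\alpha}=\frac2{3b^2c^2},\qquad\hat\ph_{n,-n}\to\sqrt c\;T_n\ph_n^\sharp ,
\]
because $h\to\sqrt c\,r^2$. Since $dE=\rho\,d\rho/c$ and $D$ fills $[c_0,c_1]$ in the limit, the form tends to \eqref{Sa}. By Lemma \ref{key} the forms are uniformly bounded by local $H^{2/5}$ norms. The embedding $\cE\subset H^{2/5}_{loc}$ is compact, so they converge in norm.

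On $\cE_m$ the multiplier $b^2l/(\pm m+l\alpha)$ is uniformly bounded. Pull-back and push-forward by the submersions $\pi_c$ are uniformly bounded in $H^s$. This proves the second claim.
\end{proof}

\begin{proposition}\label{mode}
For small $b$ there is a weight $a_*=a_0+\sum_{j=1}^3\lambda_ja_j$, with $\lambda\to0$ as $b\to0$, such that {\rm(i)--(iii)} of Theorem \ref{inv} hold for the equation $\ph=\cG(W+S^b_{a_*})\ph$ and the operators $S^b_{a_j}$.
\end{proposition}
\begin{proof}
By \eqref{W} and \eqref{hardy}, $0\le\cG W\le4/5$ in $\cE$, and $\cG W\to0$ strongly by dominated convergence. So $P=(I-\cG W)^{-1/2}$ tends strongly to $I$. Since $\cG S_{a_j}$ is compact, $P\cG S^b_{a_j}P\to\cG S_{a_j}$ in norm. Lemma \ref{stab}, applied in $\cE_m$, gives $\lambda$ and a basis of solutions converging in $\cE$ to that of Theorem \ref{inv}. Properties (ii) and (iii) are preserved under such perturbations.

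Finally, $\cG$ is pseudolocal and gains one derivative, while $W+S^b_{a_*}$ is uniformly bounded on $\cE_m$ in local Sobolev norms away from the origin. Hence the solutions and their densities are bounded in $C^\infty_{loc}(\RR^2\setminus\{0\})$. They therefore converge there, which gives (i).
\end{proof}

\subsection{The fixed point argument and the proof of Theorem \ref{main}}

We now fix $b$. With the basis of Proposition \ref{mode} put
\[
\mathcal R=W+S^b_{a_*},\qquad\psi_*=\re\big((\psi_1+i\psi_2)\E^{im\theta}\big).
\]
Let $\zeta_1=\zeta(r/3R)$, $\cG_1=\zeta_1\cG$ and $\ph_*=\zeta_1\psi_*$. Then $\ph_*=\cG_1\mathcal R\ph_*$. On densities supported in $r\le3R$, the operator $\cG_1$ maps $H^{s-1}$ to $H^s$.

\begin{lemma}\label{onto}
The finite-dimensional space of functions $G$ can be chosen so that, for every $s\ge2/5$, the map
\[
\mathcal M(y,\lambda,G,\eta)=y-\cG_1\Big(\mathcal Ry+\sum_{j=1}^3\lambda_jS^b_{a_j}\ph_*+G(U_0)\Big)-\eta\,\partial_\theta\ph_*,
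\]
where $y\in H^s$, $\lambda\in\RR^3$ and $\eta\in\RR$, is onto $H^s$.
\end{lemma}
\begin{proof}
By Lemma \ref{interp}, $\cG_1\mathcal R$ gains $1/10$ of a derivative. It is thus compact, and it suffices to consider $s=2/5$. The range of $I-\cG_1\mathcal R$ is closed and has finite codimension. So we need only show that $\ell\in H^{-2/5}$ vanishes if it annihilates the range of $\mathcal M$ with all $G\in C_0^\infty(U_0(2R),U_0(0))$ allowed.

Varying $y$ gives $\ell=\mathcal R^*\psi$ with $\psi=\cG(\zeta_1\ell)$. Hence $\ell$ is supported in $r\le2R$, and $\psi=\cG\ell$. Varying $G$ shows that the radial part of $\psi$ vanishes for $r<2R$. So the radial part of $\ell$ is zero. Therefore $\psi\in\cE$ and $\psi=\cG\mathcal R\psi$. By Proposition \ref{mode},
\[
\psi=\re\big((z_1\psi_1+z_2\psi_2)\E^{im\theta}\big),\qquad z\in\mathbb C^2 .
\]
Varying $\lambda$ and using (iii), we get $\re\big(\bar z\cdot B(1,i)^T\big)=0$ for every real symmetric matrix $B$. This means that $\re z_1=\im z_2=\im z_1+\re z_2=0$. So $z$ is a real multiple of $i(1,i)$, and $\psi=t\,\partial_\theta\psi_*$. Finally, varying $\eta$ gives $t\|\partial_\theta\psi_*\|_\cE^2=0$.
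\end{proof}

Fix $s\ge\max(d,k+3)$ and a bounded right inverse $\mathcal M^{-1}$ on $H^s$. For $X=(y,\lambda,G,\eta)$ in a small ball of radius $\varrho$ put
\[
\ph=\varepsilon(\ph_*+y),\qquad\Sigma=\Sigma\Big[U_0+\ph,\ a_*+\sum\lambda_ja_j,\ \varepsilon G,\ \Omega\Big].
\]
We first solve
\begin{equation}\label{eq}
\ph-\cG_1(\Sigma-\Sigma_0)=\varepsilon\eta\,\partial_\theta\ph_* .
\end{equation}
We have $\Sigma-\Sigma_0=\cS(\ph)+\varepsilon G(V)$. Define the remainder $\mathfrak r$ by
\begin{equation}\label{exp}
\frac{\Sigma-\Sigma_0}\varepsilon=\Big(\mathcal R+\sum\lambda_jS^b_{a_j}\Big)(\ph_*+y)+G(U_0)+\mathfrak r .
\end{equation}
It is bounded in $H^{s-9/10}$ by Lemma \ref{interp}, and it is $O(\varepsilon+|\Omega|)$ in $L^2$ by the bound on second derivatives. Hence $\mathfrak r\to0$ in $H^{s-1}$ as $(\varepsilon,\Omega)\to0$, uniformly in $X$. Equation \eqref{eq} holds at any fixed point of
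\[
X\mapsto\mathcal M^{-1}\cG_1\Big(\sum\lambda_jS^b_{a_j}y+\mathfrak r\Big).
\]
The right side has norm at most $C\varrho^2+o(1)$. So the ball is mapped into itself if first $\varrho$ and then $\varepsilon_0$ is small. The argument of $\mathcal M^{-1}$ is supported in a fixed disc, is bounded in $H^{s+1/10}$, and depends continuously on $X$ in $H^{3/5}$ by \eqref{two}. The map is therefore compact and continuous, and Schauder's theorem gives a fixed point. By \eqref{eq} and Lemma \ref{interp}, $\ph\in H^{s'}$ implies $\ph\in H^{s'+1/10}$ for $s'\ge s$. Thus $\ph\in H^\infty$, and \eqref{ans} defines an invariant function $f$ with smooth density $\Sigma$.

It remains to show that $\eta=0$. By \eqref{eq}, the potential $U=U_0+\ph$ satisfies $U-\cG\Sigma=\varepsilon\eta\,\partial_\theta\ph_*$ for $r\le3R$. We have $\int\Sigma\,\partial_\theta\cG\Sigma\,dx=0$, because $\cG$ is symmetric and commutes with rotations. Together with \eqref{torque} and \eqref{exp} this gives
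\[
0=\eta\int\Sigma\,\partial_\theta^2\ph_*\,dx=-m^2\eta\,\varepsilon\big(\|\psi_*\|^2_\cE+O(\varrho)+o(1)\big).
\]
Hence $\eta=0$, and $U=\cG\Sigma$ in a neighbourhood of the support of $f$. By Lemma \ref{pos}, $f$ is a steady wave and satisfies \eqref{rot}. Finally, by \eqref{exp},
\[
\frac{\Sigma-\Sigma_0}\varepsilon=\re\big((\sigma_1+i\sigma_2)\E^{im\theta}\big)+O(\varrho)+o(1)\quad\text{in }H^{s-1}\subset C^k,
\]
where $\sigma_1,\sigma_2$ are the densities from Proposition \ref{mode}. For small $\varrho$ and $\varepsilon_0$ this yields the bound on $\Sigma-\Sigma_0$ and \eqref{shape}. \qed

\begin{thebibliography}{99}
\bibitem{BT} J. Binney, S. Tremaine, {\it Galactic Dynamics}, 2nd ed., Princeton Univ. Press, 2008.
\bibitem{CDD} J. Campos, M. del Pino, J. Dolbeault, Relative equilibria in continuous stellar dynamics, Comm. Math. Phys. 300 (2010).
\bibitem{CV} Y. Colin de Verdi\`ere, Sur une hypoth\`ese de transversalit\'e d'Arnold, Comment. Math. Helv. 63 (1988).
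\bibitem{CG} G. Contopoulos, P. Grosb{\o}l, Stellar dynamics of spiral galaxies: self-consistent models, Astron. Astrophys. 197 (1988).
\bibitem{DL} R. J. DiPerna, P.-L. Lions, Global weak solutions of Vlasov--Maxwell systems, Comm. Pure Appl. Math. 42 (1989).
\bibitem{Fr} K. C. Freeman, Structure and evolution of barred spiral galaxies, III, Mon. Not. R. Astron. Soc. 134 (1966).
\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, Bull. Amer. Math. Soc. 7 (1982).
\bibitem{JT} M. A. Jalali, S. Tremaine, Density waves in debris discs and galactic nuclei, Mon. Not. R. Astron. Soc. 421 (2012).
\bibitem{JS} J. Jang, J. Seok, On uniformly rotating binary stars and galaxies, Arch. Ration. Mech. Anal. 244 (2022).
\bibitem{Ka} A. J. Kalnajs, Spiral structure viewed as a density wave, Proc. Astron. Soc. Australia 2 (1973).
\bibitem{KL} V. Kozlov, E. Lokharu, $N$-modal steady water waves with vorticity, J. Math. Fluid Mech. 20 (2018).
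\bibitem{LG} E. Lee, J. Goodman, Non-linear single-armed spiral density waves in nearly Keplerian discs, Mon. Not. R. Astron. Soc. 308 (1999).
\bibitem{LS} C. C. Lin, F. H. Shu, On the spiral structure of disk galaxies, Astrophys. J. 140 (1964).
\bibitem{LGJV} R. de la Llave, A. Gonz\'alez, \`A. Jorba, J. Villanueva, KAM theory without action-angle variables, Nonlinearity 18 (2005).
\bibitem{LB} D. Lynden-Bell, Can spherical clusters rotate?, Mon. Not. R. Astron. Soc. 120 (1960).
\bibitem{LO} D. Lynden-Bell, J. P. Ostriker, On the stability of differentially rotating bodies, Mon. Not. R. Astron. Soc. 136 (1967).
\bibitem{Re} G. Rein, Flat steady states in stellar dynamics -- existence and stability, Comm. Math. Phys. 205 (1999).
\bibitem{Sc} A. Schulze, Existence of axially symmetric solutions to the Vlasov--Poisson system depending on Jacobi's integral, arXiv:0803.1933.
\bibitem{SM} J. A. Sellwood, K. L. Masters, Spirals in galaxies, Annu. Rev. Astron. Astrophys. 60 (2022).
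\bibitem{Sh} F. H. Shu, On the density-wave theory of galactic spirals. I, Astrophys. J. 160 (1970).
\bibitem{SW} W. Strauss, Y. Wu, Steady states of rotating stars and galaxies, SIAM J. Math. Anal. 49 (2017).
\bibitem{ST} D. Syer, S. Tremaine, Non-axisymmetric, scale-free, razor-thin discs, Mon. Not. R. Astron. Soc. 281 (1996).
\bibitem{Ta} L. Tartar, Interpolation non lin\'eaire et r\'egularit\'e, J. Funct. Anal. 9 (1972).
\bibitem{To} A. Toomre, Group velocity of spiral waves in galactic disks, Astrophys. J. 158 (1969).
\bibitem{Tr} S. Tremaine, Slow modes in Keplerian disks, Astron. J. 121 (2001).
\end{thebibliography}

\end{document}
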